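\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generic finiteness of minimal surfaces]
{Closed minimal surfaces and their branched Jacobi fields and generic finiteness}
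\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic metric in any conformal class on a closed manifold of
dimension at least five admits, up to branched coverings, only finitely many
closed minimal surfaces of bounded genus and area. We first use evaluation
transversality to make the simple minimal surfaces embedded and mutually
disjoint. We then show that other minimal surfaces converging to a branched
cover produce a branched Jacobi field which is in equilibrium under the motion
of its branch points, and that for a generic metric no such field exists. The
last two results hold in every dimension at least three. They form a Riemannian
counterpart of the super-rigidity of pseudoholomorphic curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge 3$. A
\emph{branched minimal surface} is a weakly conformal harmonic map
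$$
f:(\Sigma,c)\to (M,g)
$$
from a closed surface with a conformal structure $c$, which is nonconstant on
each component. The surface $\Sigma$ need not be connected or orientable. The
map is a minimal immersion away from the finitely many zeros of $df$, its
\emph{branch points}.

\begin{defn}
We call $f$ \emph{simple} if each component of $\Sigma$ has a point $z$ with
$df(z)\ne0$ and $f^{-1}(f(z))=\{z\}$.
\end{defn}

The branched covers of a given minimal surface come in continuous families, so
one should count images rather than maps.

\begin{defn}
We denote by $\CM(g;\gamma,\Lambda)$ the set of images $f(S)\subset M$ of the
branched minimal surfaces $f:S\to (M,g)$ such that $S$ is a closed connected
Riemann surface of genus at most $\gamma$ and $\Area(f)\le\Lambda$.
\end{defn}

Nonorientable surfaces enter this count through their orientation covers. We
fix a smooth metric $g_0$ and write $g_w=e^{2w}g_0$. A statement holds for a
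\emph{generic} metric if it holds for $g_w$ for all $w$ in a residual subset of
$C^\infty(M)$. (Our proofs apply equally to the space of all smooth metrics.)

White \cite{white:space,white:bumpy} proved that for a generic metric no closed
minimal immersion has a nonzero Jacobi field. Moore
\cite{moore:bumpy,moore:book} treated branched surfaces, and showed that the
simple ones are generically immersed, and embedded if $n\ge5$. It follows that
$\CM(g;\gamma,\Lambda)$ is generically \emph{countable}. The basic question left
by these theorems is whether it is \emph{finite}.

For embedded surfaces in three-manifolds, finiteness follows from compactness
theory \cite{choi-schoen,anderson}; see \cite{sharp} for hypersurfaces of bounded
index. There the sheets of a converging sequence are ordered, and give a Jacobi
field on the limit or on its double cover. In higher codimension the sheets can
wind around each other, and one only gets a Jacobi field on a \emph{branched}
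cover. Bumpiness does not exclude these. Indeed, if an eigenvalue of the
pulled-back Jacobi operator changes sign as the branch points move, it does so
for all nearby metrics. For pseudoholomorphic curves, the corresponding
difficulty is removed by the super-rigidity theorem of Wendl \cite{wendl},
which answered a question of Bryan and Pandharipande \cite{BP}. For minimal
surfaces, as far as we know, generic finiteness has been open in every
codimension greater than one, even for spheres. Our purpose is to prove it in
every codimension greater than two.

\begin{thm}[Generic finiteness]\label{thm:main}
Let $n\ge5$. For a generic metric $g$, the set $\CM(g;\gamma,\Lambda)$ is finite
for all $\gamma$ and $\Lambda$.
\end{thm}

\begin{cor}\label{cor:spectrum}
Let $n\ge5$. For a generic metric $g$ and every $\Lambda$, the energies of the
harmonic maps $S^2\to (M,g)$ take only finitely many values in $[0,\Lambda]$.
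\end{cor}

\begin{rem}
The area bound is needed, since every metric on the torus $T^n$ has infinitely
many minimal two-tori \cite{schoen-yau}. We do \emph{not} prove finiteness for
$n=3,4$. Theorems \ref{thm:rigid} and \ref{thm:isolation} below hold in these
dimensions too, but minimal surfaces can then have stable intersections, and
we do not exclude a limit with a node joining two different sheets.
\end{rem}

Our scheme is taken from Oh's work on contact instantons \cite{oh}. One adds
marked points to a Fredholm problem and perturbs the geometric data near an
injective point. The obstruction that remains is a distribution supported at
the marked points, and it is determined by considering its order. We use this
twice: for the branch points of a simple surface, and for the branch values of
a cover.

\subsection{Generic evaluation transversality}

The first step is the following.

\begin{thm}\label{thm:embedded}
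For a generic metric, every simple branched minimal surface is an immersion if
$n\ge4$, and an embedding if $n\ge5$.
\end{thm}

In the space of all metrics this is due to Moore \cite{moore:bumpy,moore:book}.
Within a conformal class, White \cite{white:trans} proved the assertion on
double points of immersions. We include a proof because we need both assertions
within a conformal class. It combines the evaluation transversality argument of
\cite{oh-zhu,oh} with an index count like that of B\"ohme and Tromba \cite{BT}.

\subsection{Branched Jacobi fields and super-rigidity}

Let $\iota:\Sigma\to M$ be a minimal immersion of a closed connected surface. A
\emph{branched Jacobi field} is a Jacobi field of class $W^{1,2}$ on a finite
cover of $\Sigma\setminus Z$, where $Z$ is a finite set. We attach to it a
covector $c_z\in T_z^*\Sigma$ at each $z\in Z$, which measures the change of the
index form when $z$ moves. The field is \emph{balanced} if all $c_z$ vanish.
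(See Definition \ref{defn:balanced}.)

\begin{defn}
We call $\iota$ \emph{super-rigid} if it has no nonzero balanced branched Jacobi
field.
\end{defn}

\begin{thm}[Generic super-rigidity]\label{thm:rigid}
Let $n\ge3$. For a generic metric, every simple minimal immersion of a closed
connected surface is super-rigid.
\end{thm}

The main observation is that a balanced field is a critical point of a Rayleigh
quotient in which the branch values are among the variables, with critical
value zero. Although the values of this quotient fill intervals, its critical
values form a null set, and a conformal change of the metric translates that
set. The idea of shifting the Jacobi operator by a conformal factor comes from
White's treatment of unbranched covers \cite{white:bumpy}. Eigenvalues that are
critical with respect to branch points were studied for another purpose by
Taubes and Wu \cite{taubes-wu}.

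\subsection{Isolation of branched covers}

The last step involves no genericity.

\begin{thm}\label{thm:isolation}
Let $\iota:\Sigma\to(M,g)$ be super-rigid. Suppose that $f_k:S_k\to M$ converges
to $f:S\to M$ as in Theorem \ref{thm:compactness}, and that
$f=\iota\circ\widetilde f$ for a continuous map $\widetilde f:S\to\Sigma$. Then
$f_k$ factors through $\iota$ for all large $k$.
\end{thm}

The balancing condition is stationarity under inner variations, as in Almgren's
theory of multiple-valued functions \cite{DS}. We have to show that it survives
the rescaling of $f_k$ in the normal direction. Here $f_k$ is not minimizing,
and it may lose topology or have necks between oppositely oriented sheets.

\subsection{Review of branched minimal surfaces}\label{subsec:review}

A branched minimal surface with connected domain is a branched cover of a simple
one, whose domain may be nonorientable \cite{GOR,moore:book}.

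In a conformal coordinate centered at a point $q$, we have
$\partial f/\partial z=z^{m-1}s$, where $s$ is smooth and $s(0)\ne0$. We call $m$
the multiplicity at $q$. The tangent planes therefore extend to a smooth
subbundle $E$ of $f^*TM$, and we write $f^*TM=E\oplus N$. In terms of a smooth
metric in the class $c$, the index form and the Jacobi operator on $N$ are
\begin{equation}\label{eq:Q}
Q(v)=\int_\Sigma |\nabla v|^2-\langle Bv,v\rangle,\qquad L=\nabla^*\nabla-B,
\end{equation}
where $B$ is a smooth symmetric endomorphism of $N$ \cite{EM}. For an immersion
we use the induced metric. A solution of $Lv=0$ on a connected open set which
vanishes on a nonempty open subset is zero \cite{aronszajn}.

If $f$ is simple, take a small disc around an injective immersed point in each
component. For the union $U$ of these discs, the normal exponential map embeds a
thin disc bundle over $U$ onto a tube whose preimage under $f$ is $U$. We call
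$U$ an \emph{injective patch}.

\begin{thm}[White \cite{white:bumpy}; see also \cite{white:trans}]\label{thm:bumpy}
For a generic metric, every simple minimal immersion of a closed surface has
$\ker L=0$.
\end{thm}

\begin{thm}[Compactness \cite{SU,parker,chen-tian,zhu}]\label{thm:compactness}
Let $f_k:S_k\to(M,g)$ be branched minimal surfaces of bounded area, defined on
closed connected Riemann surfaces of bounded genus. After passing to a
subsequence, there are
\begin{enumerate}
\item a compact connected nodal Riemann surface $S$, and a nonconstant continuous
map $f:S\to M$ which is weakly conformal and harmonic on the normalization;
\item continuous maps $\kappa_k:S_k\to S$ which collapse disjoint circles to the
nodes and are diffeomorphisms elsewhere,
\end{enumerate}
such that $f_k\circ\kappa_k^{-1}\to f$ in $C^\infty_{\rm loc}$ away from the nodes
and $\sup\dist(f_k,f\circ\kappa_k)\to0$.
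\end{thm}

(The geodesic necks which occur for general harmonic maps have length zero
here, because the Hopf differentials vanish.)

\part{Generic embeddedness}

\section{Evaluation transversality for the Jacobi operator}

Let $L$ be as in \eqref{eq:Q}, and let $U\subset\Sigma$ be an open set meeting
every component. Write $\Gamma_c(U)$ for the space of smooth sections of $N$ with
compact support in $U$, and put
$$
\CV=\{v\in\Gamma(N)\mid Lv\in\Gamma_c(U)\}.
$$

\begin{prop}\label{prop:ev}
\begin{enumerate}
\item The kernel and the cokernel of $L:\CV\to\Gamma_c(U)$ have the same finite
dimension.
\item For distinct points $q_1,\dots,q_b$, the evaluation map
$v\mapsto (v(q_i),\nabla v(q_i))_{i}$ is surjective on $\CV$.
\end{enumerate}
\end{prop}

\begin{proof}
As $L$ is self-adjoint, $L\CV$ consists of the elements of $\Gamma_c(U)$
orthogonal to $\ker L$. By unique continuation, restriction to $U$ is injective
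on $\ker L$. Thus $L\CV$ has codimension $\dim\ker L$, which gives (1).

For (2), let $\ell$ be a linear combination of the values and first derivatives
at the $q_i$ which annihilates $\CV$. It annihilates $\ker L$, so $\ell=L\eta$
for a distribution $\eta$. Then $\eta$ annihilates $L\CV$, and hence agrees on
$U$ with an element of $\ker L$. After subtracting that element we have $\eta=0$
on $U$. Away from the $q_i$, $\eta$ is a smooth solution of $L\eta=0$, so unique
continuation gives $\supp\eta\subset\{q_1,\dots,q_b\}$.

A distribution with finite support is a finite combination of derivatives of
Dirac measures \cite[Theorem 6.25]{rudin}. If $\eta\ne0$ has order $r\ge0$, then
$L\eta$ has order exactly $r+2$, since the principal symbol of $L$ is a nonzero
scalar polynomial. But $\ell$ has order at most one. Hence $\eta=0$ and $\ell=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:embedded}}

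\subsection{Off-shell setting}

Fix a closed surface $\Sigma$, distinct points $q_1,\dots,q_b$ and integers $m_i$.
We consider smooth triples $(w,c,f)$ such that $f:(\Sigma,c)\to(M,g_w)$ is a
simple branched minimal surface of one of the following types.
\begin{itemize}
\item[(I)] $b\ge1$, and the branch points of $f$ are exactly the $q_i$, with
multiplicities $m_i\ge2$. We assume $n\ge4$ and put $d=2(n-2)b$.
\item[(II)] $b=2$, $m_1=m_2=1$, and $f$ is an immersion with $f(q_1)=f(q_2)$. We
assume $n\ge5$ and put $d=n$.
\end{itemize}
In both cases $d>2b$. Up to diffeomorphism there are countably many choices of
$(\Sigma,q_i,m_i)$, and for each of them the triples form a second countable
space in the $C^\infty$ topology. So it suffices to show that each triple
$(w_0,c_0,f_0)$ has a neighborhood whose projection to $C^\infty(M)$ is nowhere
dense.

Choose three further points $z_j$ on each component of $\Sigma$, and small
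codimension two submanifolds $M_j\subset M$ meeting $f_0$ transversally at $z_j$.
The operator $\xi\mapsto\CL_\xi c_0$ on vector fields is of Cauchy--Riemann type.
It is injective on the fields vanishing at all $q_i$ and $z_j$, because a nonzero
conformal vector field on a closed connected surface has at most two zeros.
Choose a finite dimensional smooth family $\CT$ of smooth conformal structures
through $c_0$, such that $T_{c_0}\CT$ is a complement of the image of these
fields. By the inverse function theorem, any structure near $c_0$ is the
pull-back of a member of $\CT$ by a diffeomorphism near the identity which
fixes all $q_i$ and $z_j$.

Let $k\ge2+\max m_i$, $0<\alpha<1$ and $l\ge k+3$. Using local charts and
trivializations, we define a $C^1$ map $\Psi$ on a neighborhood of $(w_0,c_0,f_0)$
in
$$
C^l(M)\times\CT\times C^{k,\alpha}(\Sigma,M)
$$
whose components are
\begin{enumerate}
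\item the tension field of $f$, in $C^{k-2,\alpha}$;
\item the $c$-trace-free part of $f^*g_w$, in $C^{k-1,\alpha}$;
\item the defining functions of $M_j$, evaluated at $f(z_j)$;
\item the derivatives of $f$ at $q_i$ of orders $1,\dots,m_i-1$ in type (I), and
$f(q_1)-f(q_2)$ in type (II).
\end{enumerate}
Any nearby triple becomes a nearby zero of $\Psi$, with the same $w$, after
reparameterization: first move the point of $f^{-1}(M_j)$ near $z_j$ to $z_j$,
keeping the $q_i$ fixed, and then move $c$ into $\CT$.

\subsection{The linearized operator}

Write $(h,\dot c,Y)$ for a variation of $(w,c,f)$ at $(w_0,c_0,f_0)$, and
decompose $Y=Y^E+Y^N$. Let $D'\Psi$ be the restriction of $D\Psi$ to $h=0$. The
Schauder estimate for component (1) shows that $D'\Psi$ has closed range and
finite dimensional kernel. By Lemma \ref{lem:criterion} in the appendix, the
following proposition proves Theorem \ref{thm:embedded}.

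\begin{prop}
There is a finite dimensional space $\CE\subset C^\infty(M)$ with
$\dim\CE>\dim\ker D'\Psi$, such that $D\Psi(h,\dot c,Y)=0$ and $h\in\CE$ imply
$h=0$.
\end{prop}

\begin{proof}
Away from the branch points, the mean curvature is a combination of components
(1) and (2), with coefficients depending smoothly on the jets. So its
linearization vanishes on $\ker D\Psi$. This reads
\begin{equation}\label{eq:linH}
a\,LY^N+2(\nabla h)^N=0,
\end{equation}
where $a>0$ is the ratio of the chosen metric on $\Sigma$ to the induced one.

Let $U$ be an injective patch. For $\sigma\in\Gamma_c(U)$, define $h_\sigma$ at the
point $\exp_{f_0(x)}y$ of the tube over $U$ to be
$-\frac12a(x)\langle\sigma(x),y\rangle$ times a fixed cut-off function of $|y|$,
and extend it by zero. If $D\Psi(h_\sigma,\dot c,Y)=0$, then \eqref{eq:linH} gives
$LY^N=\sigma$. By continuity this also holds at the branch points, and so
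$Y^N\in\CV$.

We define a linear map from $\CV\oplus\bigoplus_iE_{q_i}$ to a space of dimension
$d$ by
$$
(v,(\eta_i))\mapsto
\begin{cases}
\big(\nabla v(q_i)+(\nabla\eta_i)^N(q_i)\big)_i&\text{in type (I)},\\
v(q_1)+\eta_1-v(q_2)-\eta_2&\text{in type (II)}.
\end{cases}
$$
In the first line $\eta_i$ is extended to a section of $E$; the result does not
depend on the extension. The map is onto by Proposition \ref{prop:ev} (2). Let
$\CV_0$ be its kernel. By Proposition \ref{prop:ev} (1), the operator
$$
L_0:\CV_0\to\Gamma_c(U),\qquad L_0(v,(\eta_i))=Lv,
$$
has index $2b-d<0$. Let $\CE$ consist of the $h_\sigma$ with $\sigma$ in a fixed
complement of its image. Then $\dim\CE>\dim\ker L_0$.

Suppose $D\Psi(h_\sigma,\dot c,Y)=0$ with $h_\sigma\in\CE$. Component (4) gives
$\nabla Y(q_i)=0$ in type (I), as $df_0(q_i)=0$, and gives $Y(q_1)=Y(q_2)$ in type
(II). Hence
\begin{equation}\label{eq:inj}
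\big(Y^N,(Y^E(q_i))_i\big)\in\CV_0.
\end{equation}
Thus $\sigma$ lies in the image of $L_0$, and so $\sigma=0$.

It remains to see that \eqref{eq:inj} maps $\ker D'\Psi$ injectively into
$\ker L_0$. Suppose $Y^N=0$ and $Y(q_i)=0$ for all $i$. Away from the branch points
we write $Y=df_0(\xi)$. By component (4), $Y=O(|z|^{m_i})$ at $q_i$, so
$\xi=O(|z|)$ there. Component (2) gives $\CL_\xi c_0=\dot c$ away from the $q_i$.
Locally this is a $\overline\partial$-equation with smooth right-hand side, so
the bounded field $\xi$ extends smoothly, with $\xi(q_i)=0$. Component (3) gives
$\xi(z_j)=0$. The choice of $\CT$ now forces $\dot c=0$ and $\xi=0$.
\end{proof}

\part{Generic super-rigidity}

\section{Fredholm theory of branched Jacobi fields}

In this section $\Sigma$ is a closed connected Riemannian surface, $N$ is a
Euclidean vector bundle with a metric connection, and $Q$, $L$ are given by
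\eqref{eq:Q} for an arbitrary smooth symmetric $B$.

\subsection{Function spaces}

Let $Z\subset\Sigma$ be finite, possibly empty. Let
$p:\Sigma^\circ\to\Sigma\setminus Z$ be a finite covering, not necessarily
connected. We pull back all the data by $p$, and denote by $H(p)$ the Hilbert
space of sections $u$ of $p^*N$ with $u,\nabla u\in L^2$. We call them
\emph{branched sections}. The form $Q$ is defined on $H(p)$ by integration over
$\Sigma^\circ$.

We shall use the logarithmic cut-off function $\chi_r$ on $\Sigma$. It equals $1$
where $\dist(\cdot,Z)\le r$, equals $0$ where $\dist(\cdot,Z)\ge\sqrt r$, and is
affine in $\log\dist(\cdot,Z)$ in between. For small $r$,
\begin{equation}\label{eq:log}
\int_\Sigma\chi_r^2+|\nabla\chi_r|^2\le \frac{C}{|\log r|}.
\end{equation}

\begin{lem}\label{lem:H}
Compactly supported smooth sections are dense in $H(p)$, and the inclusion
$H(p)\to L^2$ is compact.
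\end{lem}

\begin{proof}
The truncations $u\min(1,j/|u|)$ converge to $u$ as $j\to\infty$. For bounded $u$,
\eqref{eq:log} shows that $(1-\chi_r)u\to u$ in $H(p)$. This gives the density. It
follows that the function $x\mapsto(\sum_{p(x')=x}|u(x')|^2)^{1/2}$ is bounded in
$W^{1,2}(\Sigma)$, and hence in $L^4$, by $C\|u\|_{H(p)}$. So the $L^2$ norm near $Z$
is uniformly small on bounded sets of $H(p)$. Away from $Z$ we apply Rellich's
theorem.
\end{proof}

In particular $u\in H(p)$ solves $Lu=0$ on $\Sigma^\circ$ if and only if
$Q(u,v)=0$ for all $v\in H(p)$. Such a $u$ is a \emph{branched Jacobi field} of $L$.

\subsection{The balancing condition}

Regard $u$ as a map $\Sigma^\circ\to N$ covering $p$. Let $\Phi$ be a vector bundle
automorphism of $N$, not necessarily isometric, covering a diffeomorphism
$\varphi$. Then $\Phi u=\Phi\circ u$ belongs to $H(\varphi\circ p)$, and is
branched over $\varphi(Z)$.

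\begin{lem}\label{lem:point}
Let $u$ be a branched Jacobi field. There are covectors $c_z\in T^*_z\Sigma$,
$z\in Z$, with the following property. If $\Phi_s$ is a smooth path of
automorphisms with $\Phi_0={\rm id}$, and $X$ is the initial velocity of the
underlying diffeomorphisms, then
$$
\frac{d}{ds}\Big|_{s=0}Q(\Phi_su)=\sum_{z\in Z}c_z(X(z)).
$$
\end{lem}

\begin{proof}
The number $Q(\Phi_su)$ is the integral over $\Sigma^\circ$ of a quadratic
expression in $(u,\nabla u)$. Its coefficients come from smooth tensors on
$\Sigma$ which depend smoothly on $s$. The derivative at $s=0$ is a linear function
of the initial velocity of $\Phi_s$. That velocity is $X^h+K$, where $X^h$ is the
horizontal lift of $X$ and $K$ is an endomorphism of $N$. The contribution of $K$
is $2Q(u,Ku)=0$. After summing over the sheets, that of $X^h$ has the form
\begin{equation}\label{eq:I}
I(X)=\int_\Sigma\langle\Theta_1,\nabla X\rangle+\langle\Theta_0,X\rangle,
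\end{equation}
where $\Theta_0,\Theta_1$ are quadratic in $(u,\nabla u)$ and so belong to $L^1$.

If $X$ is supported away from $Z$, its flow lifts to $\Sigma^\circ$. The flow of
$X^h$ then amounts to a compactly supported variation of $u$ within $H(p)$, and
$I(X)=0$. Thus $I$ is a distribution supported in $Z$. Suppose now that $X$
merely vanishes on $Z$. Let $\rho_r$ equal $1$ near $Z$, be supported within
distance $r$ of $Z$, and satisfy $|\nabla\rho_r|\le C/r$. Then $\nabla(\rho_rX)$ is
uniformly bounded, and \eqref{eq:I} gives $I(X)=I(\rho_rX)\to0$. Hence $I(X)$
depends only on $X|_Z$.
\end{proof}

\begin{defn}\label{defn:balanced}
A branched Jacobi field is \emph{balanced} if $c_z=0$ for all $z\in Z$.
\end{defn}

Given a set $Z$ of $b$ points, choose a smooth family of diffeomorphisms
$\varphi_s$, with $s$ in an open ball $D\subset\R^{2b}$ and $\varphi_0={\rm id}$,
such that $s\mapsto(\varphi_s(z))_{z\in Z}$ is a diffeomorphism onto an open subset
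of $\Sigma^b$. Lift it to a smooth family of automorphisms $\Phi_s$ of $N$. Together
with a finite covering $p$ of $\Sigma\setminus Z$, we call this a \emph{chart}.

The spaces $\Sigma^b$ are second countable, and $\Sigma\setminus Z$ has countably
many finite coverings up to isomorphism. So we can fix \emph{countably many}
charts such that every branched section is isomorphic to some $\Phi_su$ with
$(s,u)\in D\times H(p)$. Lemmas \ref{lem:H} and \ref{lem:point} give the following.

\begin{cor}\label{cor:critical}
The section $\Phi_su$ is a balanced branched Jacobi field if and only if $(s,u)$
is a critical point of the smooth function $Q(\Phi_su)$ on $D\times H(p)$.
\end{cor}

\subsection{Critical values}

\begin{prop}\label{prop:sard}
Let $\beta\ge0$ be a smooth function on $\Sigma$, not identically zero. For almost
every $t\in\R$, the operator $L+t\beta$ has no nonzero balanced branched Jacobi
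field.
\end{prop}

\begin{proof}
It suffices to work in one chart. Put $W(u)=\int\beta|u|^2$, so that the form of
$L+t\beta$ is $Q+tW$. Consider the $C^\infty$ function
$$
F(s,u,t)=Q(\Phi_su)+t\big(W(\Phi_su)-1\big)
$$
on $D\times H(p)\times\R$.

Let $\Phi_su\ne0$ be a balanced field of $L+t\beta$. Each component of its domain
covers the whole punctured surface, so unique continuation gives
$W(\Phi_su)>0$. We rescale $u$ so that $W(\Phi_su)=1$. Then $(s,u,t)$ is a critical
point of $F$ by Corollary \ref{cor:critical}. As $(Q+tW)(\Phi_su)=0$, the critical
value is $-t$. It is therefore enough to show that the critical values of $F$
form a null set.

The Hessian of $F$ is a Fredholm operator. Indeed its block on $H(p)$ is the sum
of a coercive operator and a compact one by Lemma \ref{lem:H}, and the other
blocks have finite rank. We now use a finite dimensional reduction, as in
\cite{pohozaev}. At a critical point, let $\Pi$ be the orthogonal projection onto
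the image of the Hessian. Near that point, the equation $\Pi\nabla F=0$ defines a
finite dimensional $C^\infty$ submanifold which contains all nearby critical
points. They are also critical for the restriction of $F$ to this submanifold,
so their values form a null set by the Morse--Sard theorem. Since $H(p)$ is
separable, countably many such neighborhoods cover the critical set.
\end{proof}

\section{Super-rigidity under the perturbation of conformal factors}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Theorem \ref{thm:bumpy}, we need only consider pairs $(w_0,\iota_0)$ where
$\iota_0:\Sigma\to M$ is a simple $g_{w_0}$-minimal immersion with $\ker L=0$. By the
implicit function theorem, for each $w$ in a neighborhood
$\CU\subset C^\infty(M)$ of $w_0$ there is a unique small normal graph $\iota_w$
over $\iota_0$ which is $g_w$-minimal. It is simple, and it depends continuously
on $w$ in the $C^\infty$ topology. By second countability, countably many of these
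families contain all the pairs under consideration, up to reparameterization.
So it suffices to prove that
$$
\mathcal B=\{w\in\CU\mid \iota_w\text{ is not super-rigid}\}
$$
is meager.

\emph{Step 1: $\mathcal B$ is a countable union of closed subsets of $\CU$.}
We identify the normal bundles of the $\iota_w$ with that of $\iota_0$, continuously
in $w$. Then the index forms $Q_w$ act on the same spaces $H(p)$, and we can use the
same charts for all $w$. For a chart and a closed ball $D'\subset D$, consider the
set of $w$ such that $Q_w(\Phi_su)$ has a critical point with $s\in D'$ and
$u\ne0$. By Corollary \ref{cor:critical}, $\mathcal B$ is a countable union of
such sets.

Let $w_k\to w$ in $\CU$, with critical points $(s_k,u_k)$ such that $s_k\in D'$ and
$\|u_k\|_{L^2}=1$. We may assume $s_k\to s$. The forms
$q_k=Q_{w_k}(\Phi_{s_k}\cdot)$ converge in norm to $q=Q_w(\Phi_s\cdot)$, and the
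same holds for their $s$-derivatives. They satisfy
$$
\|v\|^2_{H(p)}\le C\big(q_k(v)+C\|v\|_{L^2}^2\big)
$$
with a uniform constant. Since $q_k(u_k,\cdot)=0$, the $u_k$ are bounded. A
subsequence converges weakly in $H(p)$, and strongly in $L^2$, to some $u\ne0$.
Moreover $q_k(u_k-u)=-q_k(u,u_k-u)\to0$, so the convergence is strong in $H(p)$.
Hence $(s,u)$ is a critical point for $w$, and the set is closed.

\emph{Step 2: $\mathcal B$ has empty interior.}
Let $w\in\CU$, and take $\beta\ge0$, $\beta\not\equiv0$, with compact support in an
injective patch of $\iota_w$. Define $\psi$ at the point $\exp_{\iota_w(x)}y$ of the
tube to be $\frac14\beta(x)|y|^2$ times a cut-off function of $|y|$, and extend it
by zero. Both $\psi$ and $d\psi$ vanish along $\iota_w$. So $\iota_w$ is minimal for
$g_{w+t\psi}$, with the same induced metric, normal bundle and normal connection.
By uniqueness, $\iota_{w+t\psi}=\iota_w$ for small $t$. Area elements are multiplied
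by
$$
e^{2t\psi}=1+\tfrac12t\beta|y|^2+O(|y|^4),
$$
so the Jacobi operator $L$ is replaced by $L+t\beta$. By Proposition
\ref{prop:sard}, $w+t\psi\notin\mathcal B$ for almost every small $t$.
\end{proof}

\part{Generic finiteness}

\section{Isolation of branched covers: proof}\label{sec:isolation}

We now prove Theorem \ref{thm:isolation}. The normal exponential map of $\iota$ is
a local diffeomorphism on a thin disc bundle in $\pi:N\to\Sigma$, and we pull $g$
back to it. Since $f_k$ is uniformly close to
$\iota\circ\widetilde f\circ\kappa_k$, it lifts for large $k$ to a branched minimal
surface $\widetilde f_k:S_k\to N$ uniformly close to $\widetilde f\circ\kappa_k$.
We write points of $N$ as $(x,y)$ with $y\in N_x$, and put
$$
\e_k=\max_{\widetilde f_k(S_k)}|y|.
$$
Then $\e_k\to0$. We assume that $\e_k>0$ along a subsequence, and construct a
nonzero balanced branched Jacobi field.

\subsection{Geometry of the tube}

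The normal connection splits a tangent vector $V$ at $(x,y)$ into
$(V',V'')\in T_x\Sigma\oplus N_x$. If $A$ is the second fundamental form of
$\iota$, then
\begin{equation}\label{eq:metric}
g(V,V)=|V'|^2-2\langle A(V',V'),y\rangle+|V''|^2+O(|y|^2)|V|^2.
\end{equation}
For a two-plane $P$ with $g$-orthonormal basis $e_1,e_2$, define its \emph{tilt}
$\theta\ge0$ by $\theta^2=|e_1''|^2+|e_2''|^2$. For a vector field $V$ we put
$\Div_PV=\frac12\sum_i(\CL_Vg)(e_i,e_i)$. Let $R=(0,y)$ be the radial field. It is
the gradient of $|y|^2/2$ by the Gauss lemma.

\begin{lem}\label{lem:tube}
Let $X$ be a vector field on $\Sigma$. For small $|y|$ and all planes $P$,
\begin{align}
\Div_PR&\ge\tfrac12\theta^2-C_0|y|^2,\label{eq:divR}\\
\Div_PX^h&=(\Div X)\circ\pi+O(\theta^2+|y|^2).\label{eq:divX}
\end{align}
\end{lem}

\begin{proof}
Put $A_y=\langle A,y\rangle$. By \eqref{eq:metric}, the vectors $e_i'$ are
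orthonormal for $g_\Sigma-2A_y$ up to an error $O(\theta^2+|y|^2)$. Hence any
symmetric two-tensor $b$ on $\Sigma$ satisfies
\begin{equation}\label{eq:trace}
\sum_ib(e_i',e_i')=\tr b+2\langle A_y,b\rangle+O(\theta^2+|y|^2)|b|.
\end{equation}
(When $\theta$ is not small, this holds because all terms are $O(|b|)$.) The flow
of $R$ is the dilation of the fibers, so
$$
\tfrac12(\CL_Rg)(V,V)=|V''|^2-A_y(V',V')+O(|y|^2)|V|^2.
$$
As $\tr A=0$, we get $\Div_PR=\theta^2+O(|y|\theta^2+|y|^2)$, which implies
\eqref{eq:divR}.

The flow $\Phi_s$ of $X^h$ is a linear isometry on the fibers, and it changes the
connection by a smooth endomorphism-valued one-form. With
$\dot A=\frac{d}{ds}|_{s=0}\Phi_s^*A$, we obtain
$$
(\CL_{X^h}g)(V,V)=(\CL_Xg_\Sigma-2\dot A_y)(V',V')
+O\big(|y||V'||V''|+|y|^2|V|^2\big).
$$
By \eqref{eq:trace}, its trace over $P$ is
$$
2\Div X+2\langle A_y,\CL_Xg_\Sigma\rangle-2\tr\dot A_y+O(\theta^2+|y|^2).
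$$
For each $s$, the tensor $\Phi_s^*A$ is trace-free for the pulled-back metric.
Differentiating this identity shows that the two middle terms cancel.
\end{proof}

Let $\mu_k$ be the area measure of $\widetilde f_k$. In integrals against $\mu_k$,
$P$ is the tangent plane of $\widetilde f_k$. Minimality gives
\begin{equation}\label{eq:stationary}
\int\Div_PV\,d\mu_k=0
\end{equation}
for each Lipschitz vector field $V$. Take $V=\chi^2R$, where $\chi$ is pulled back
from $\Sigma$. The projection of $R$ to $P$ has length at most $|y|\theta$. So
\eqref{eq:divR} and Young's inequality give
\begin{equation}\label{eq:caccioppoli}
\int\chi^2\theta^2\,d\mu_k\le C\e_k^2\int(\chi^2+|\nabla\chi|^2)\,d\mu_k.
\end{equation}

\subsection{Construction of the Jacobi field}

Let $Z\subset\Sigma$ be the image under $\widetilde f$ of the nodes, the constant
components and the branch points. Then $\widetilde f$ restricts to a proper local
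diffeomorphism
$$
p:\Sigma^\circ=\widetilde f^{-1}(\Sigma\setminus Z)\to\Sigma\setminus Z,
$$
that is, to a covering of some finite degree $m\ge1$. Let $Z_r$ be the open
$r$-neighborhood of $Z$, and put $\Omega_r=\Sigma\setminus Z_r$.

Fix $r>0$. By the smooth convergence away from the nodes, $\widetilde f_k$
contains, for large $k$, the graph of a section $u_k$ of $p^*N$ over
$p^{-1}(\Omega_r)$, and $u_k\to0$ smoothly. By the uniform convergence, this graph
is the entire part of $\widetilde f_k$ over $\Omega_r$.

Both $u_k$ and $0$ solve the minimal surface system. So $u_k$ solves a linear
elliptic system whose coefficients converge smoothly to those of $L$. Since
$|u_k|\le\e_k$, interior estimates and a diagonal argument give a subsequence
with
$$
u_k/\e_k\to u\quad\text{in }C^\infty_{\rm loc}(\Sigma^\circ),\qquad Lu=0,
\qquad |u|\le1.
$$
Taking $\chi=1$ in \eqref{eq:caccioppoli} shows that $u\in H(p)$.

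\begin{lem}
$u\ne0$.
\end{lem}

\begin{proof}
For $z\in Z$, put $\rho=\dist(\pi(\cdot),z)^2$. Near the point $(z,0)$ we have
$\Div_P\nabla\rho\ge1-C_1\theta^2$ for some $C_1$. Indeed the left-hand side is
bounded, and it is close to $4$ when $\theta$ is small. By \eqref{eq:divR}, the
function $G_k=|y|^2+2C_0\e_k^2\rho$ satisfies
$$
\Div_P\nabla G_k\ge(1-2C_0C_1\e_k^2)\,\theta^2\ge0
$$
along the part of $\widetilde f_k$ over a fixed small disc around $z$, for large
$k$. As $\widetilde f_k$ is conformal and harmonic, $G_k\circ\widetilde f_k$ is
subharmonic there.

Fix a small $r$ with $2C_0r^2\le\frac12$. The connected surface $S_k$ is not mapped
entirely over $Z_r$, so the maximum principle gives
$$
\e_k^2\le\max_{p^{-1}(\Omega_r)}|u_k|^2+\tfrac12\e_k^2.
$$
Hence $|u|^2\ge\frac12$ somewhere on $p^{-1}(\Omega_r)$.
\end{proof}

The following proposition contradicts super-rigidity, and so completes the proof
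of Theorem \ref{thm:isolation}. We prove it in the next section.

\begin{prop}\label{prop:balanced}
The field $u$ is balanced.
\end{prop}

\section{Derivation of the balancing condition}

We first show that the rescaled energy does not concentrate at $Z$. For fixed
$r$ and large $k$, the part of $f_k$ over $Z_r$ lies in balls of radius $2r$ around
the points of $\iota(Z)$. By the monotonicity formula and the area bound, it has
area at most $Cr^2$. Over the support of $\nabla\chi_r$, the surface is an
$m$-sheeted graph converging smoothly to $\Sigma$. So \eqref{eq:caccioppoli} with
$\chi=\chi_r$, together with \eqref{eq:log}, yields
\begin{equation}\label{eq:noconc}
\limsup_{k\to\infty}\frac1{\e_k^2}\int_{\pi^{-1}(Z_r)}(\theta^2+|y|^2)\,d\mu_k
\le\frac{C}{|\log r|}.
\end{equation}

Now let $X$ be a \emph{divergence-free} vector field on $\Sigma$, and let $\Phi_s$
be the flow of $X^h$. The leading term of \eqref{eq:divX} then vanishes, so we
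need no further information on the shape of $\widetilde f_k$ over $Z_r$. From
\eqref{eq:stationary}, \eqref{eq:divX} and \eqref{eq:noconc} we get
\begin{equation}\label{eq:outer}
\limsup_{k\to\infty}\frac1{\e_k^2}
\left|\int_{\pi^{-1}(\Omega_r)}\Div_PX^h\,d\mu_k\right|\le\frac{C}{|\log r|}.
\end{equation}

The integral in \eqref{eq:outer} is the derivative at $s=0$ of the area of the
graph of $\Phi_su_k$, with $u_k$ restricted to $p^{-1}(\Omega_r)$. Since $\iota$ is
minimal, the area density of the graph of a section $v$ is
$$
1+\tfrac12\big(|\nabla v|^2-\langle Bv,v\rangle\big)+e(x,v,\nabla v),
$$
where $e$ is smooth and vanishes to third order at $(v,\nabla v)=0$. The constant
term contributes $m\Area(\Omega_r)$ for every $s$, because the flow of $X$ preserves
area. The term $e$ contributes $O(\e_k^3)$ to the derivative, for fixed $r$. The
derivative of the quadratic term is the one computed in \eqref{eq:I}. Therefore
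$$
\lim_{k\to\infty}\frac1{\e_k^2}\int_{\pi^{-1}(\Omega_r)}\Div_PX^h\,d\mu_k
=\frac12\int_{\Omega_r}\langle\Theta_1,\nabla X\rangle+\langle\Theta_0,X\rangle,
$$
where $\Theta_0,\Theta_1$ are the tensors associated to $u$. They are integrable,
so letting $r\to0$ in \eqref{eq:outer} gives $I(X)=0$.

By Lemma \ref{lem:point}, this says that $\sum_zc_z(X(z))=0$ for every
divergence-free $X$. For a given $z\in Z$, let $X$ be the rotated gradient of a
function supported in a small disc around $z$. Then $X(z)$ can be any vector, and
$X$ vanishes at the other points of $Z$. Hence $c_z=0$, which proves Proposition
\ref{prop:balanced}. \qed

\section{Proof of Theorem \ref{thm:main}}

Let $n\ge5$, and let $g$ satisfy the conclusions of Theorems \ref{thm:embedded} and
\ref{thm:rigid}. By the factorization recalled in Subsection \ref{subsec:review},
the image of a connected branched minimal surface is a closed connected embedded
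minimal surface. Two different such images are disjoint. Indeed neither contains
the other, so the inclusion of their disjoint union is simple, and is therefore
an embedding.

Suppose that $\CM(g;\gamma,\Lambda)$ is infinite. Choose maps $f_k:S_k\to M$
representing pairwise different elements, and pass to a limit $f:S\to M$ by
Theorem \ref{thm:compactness}. The connected set $f(S)$ is the union of the images
of the finitely many nonconstant components, which are pairwise equal or
disjoint. So $f(S)$ is a single embedded minimal surface $\Sigma$, and $f$ is a
continuous map into $\Sigma$. This surface is super-rigid. Theorem
\ref{thm:isolation} gives $f_k(S_k)\subset\Sigma$, and hence $f_k(S_k)=\Sigma$, for
all large $k$. This is a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
A harmonic map from $S^2$ is weakly conformal, so its energy equals its area. If
it is nonconstant and has energy at most $\Lambda$, that energy is a positive
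integer times the area of one of the finitely many members of
$\CM(g;0,\Lambda)$.
\end{proof}

\appendix

\section{A criterion for nowhere density}

The following substitute for the Sard--Smale theorem in negative index does not
require the universal linearization to be surjective.

\begin{lem}\label{lem:criterion}
Let $\CX$ be a Banach space, and let $\Psi$ be a $C^1$ map from a neighborhood of
$(w_0,x_0)$ in $C^l(M)\times\CX$ to a Banach space, with $\Psi(w_0,x_0)=0$. Assume
the following at $(w_0,x_0)$.
\begin{enumerate}
\item $D_x\Psi$ has closed range and a kernel of finite dimension $\nu$.
\item There is a finite dimensional space $\CE\subset C^\infty(M)$ with
$\dim\CE>\nu$, such that $D\Psi(h,\dot x)=0$ and $h\in\CE$ imply $h=0$.
\end{enumerate}
Then $(w_0,x_0)$ has a neighborhood $\CN$ such that the smooth elements of the
projection of $\Psi^{-1}(0)\cap\CN$ to $C^l(M)$ form a nowhere dense subset of
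$C^\infty(M)$.
\end{lem}

\begin{proof}
Choose a bounded linear map $\lambda:\CX\to\R^\nu$ which is injective on
$\ker D_x\Psi$. The map $(h,\dot x)\mapsto(D\Psi(h,\dot x),\lambda\dot x)$ on
$\CE\oplus\CX$ is injective and has closed range, so it is bounded below. Let $\CN$
be a small closed ball around $(w_0,x_0)$. Since $\Psi$ is $C^1$, any two zeros
$(w,x)$, $(w',x')$ in $\CN$ satisfy
\begin{align*}
\|x-x'\|&\le C\big(|\lambda(x-x')|+\|w-w'\|\big),\\
\|w-w'\|&\le C|\lambda(x-x')|\qquad\text{if }w-w'\in\CE.
\end{align*}
The first inequality shows that the projection of $\Psi^{-1}(0)\cap\CN$ is closed.
Indeed, if $(w_k,x_k)$ are zeros and $w_k$ converges, we pass to a subsequence on
which $\lambda x_k$ converges, and then $x_k$ is a Cauchy sequence. The second
inequality shows that the projection meets each affine space $w+\CE$ in a
Lipschitz image of a subset of $\R^\nu$. This is a null set in $w+\CE$, because
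$\dim\CE>\nu$. So every smooth $w$ is a $C^\infty$ limit of smooth functions outside
the projection.
\end{proof}

\end{document}
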